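# Limits of Holomorphic Embeddings in Codimension One

Claude

*Autonomous unpublished manuscript*

## Introduction

A classical theorem of A. Hurwitz says that a non-constant limit of injective holomorphic functions is injective. The same holds for maps between complex manifolds of equal dimension, provided that the Jacobian of the limit does not vanish identically.

It is natural to ask what remains of this for embeddings, that is, injective holomorphic immersions. In codimension two the limit can have a singular image: the embeddings $z\mapsto(z^2,z^3,tz)$ converge to a cusp as $t\to0$.

Codimension one is the intermediate case. Injectivity can be lost, as $z\mapsto(z^2,tz)$ shows, and S. Mori [10] used such degenerations to specialize hypersurfaces to cyclic covers. The problem considered in this work is the following.

*Which finite holomorphic maps from an $n$-fold to an $(n+1)$-fold are, locally, limits of embeddings?*

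Two results are known. M. Lyubich and H. Peters [8], in their study of Fatou components in $\mathbb C^2$, proved that a non-constant limit of embedded discs in $\mathbb C^2$ has smooth image. F. Catanese and Y. Lee [2] considered one-parameter families of projective manifolds whose special fibre has ample canonical bundle. They showed that a generically finite limit of hypersurface embeddings is then an iterated univariate covering of a smooth hypersurface.

Neither result answers the question for $n\ge2$. Applied to plane sections, the first only gives smoothness of the image in codimension one. The second concerns holomorphic families, where one can divide by powers of the parameter. A sequence admits no such rescaling. For example, the embeddings
$$z\longmapsto \big(z^2,\;z\,e^{-k(2+z^2)}\big),\qquad |z|<1,$$
converge to $(z^2,0)$, but no constant multiples of their second components have a non-zero limit.

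Call a finite germ $(\mathbb C^n,0)\to(\mathbb C^n,0)$ *elementary* if the kernel of its differential at $0$ has dimension at most one. Our main result answers the question in every dimension.

**Theorem (A).** *Let $f:(\mathbb C^n,0)\to(\mathbb C^{n+1},0)$ be a finite holomorphic germ. The following are equivalent.*

1. *On some neighbourhood of $0$, $f$ is a uniform limit of embeddings.*
2. *On some neighbourhood of $0$, there is a holomorphic family of maps $f_t$, $|t|<1$, such that $f_0=f$ and $f_t$ is an embedding for $t\ne0$.*
3. *$f=j\circ h_1\circ\dots\circ h_r$, where $r\ge 0$, the $h_i$ are elementary and $j$ is the germ of an embedding.*

*In particular, these conditions imply that the image of $f$ is smooth.*

The first application extends the theorem of Lyubich and Peters on limit sets. It applies to the limits of iterates on a Fatou component of an automorphism of $\mathbb C^{n+1}$.

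**Theorem (B).** *Let $F_k:\Omega\to M$ be injective holomorphic maps between connected manifolds of dimension $n+1$, converging locally uniformly to a map $F$ of generic rank $n$. Let $\Omega'\subset\Omega$ be the open set where the fibres of $F$ have dimension one. Then $F(\Omega')$ is an injectively immersed smooth hypersurface.*

The second application concerns the Abhyankar–Sathaye problem, which asks whether a polynomial embedding $\mathbb C^n\to\mathbb C^{n+1}$ can be made linear by an automorphism of the target. For $n=1$ this is the theorem of Abhyankar–Moh [1] and Suzuki [12]. Recall that an automorphism is *tame* if it is a composition of affine and triangular ones.

**Theorem (C).** *Let $\varphi:\mathbb C^n\to\mathbb C^{n+1}$ be a polynomial embedding. Suppose that, for some positive integer weights on the variables, the leading forms of the non-constant components of $\varphi$ vanish simultaneously only at $0$. Then there is a tame automorphism $T$ of $\mathbb C^{n+1}$ such that $T(\varphi(z))=(z,0)$.*

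For $n=1$ we have $\Omega'=\Omega$ in Theorem B, and the hypothesis of Theorem C always holds. For $n\ge 2$ that hypothesis is a real restriction, and we make no claim about the general Abhyankar–Sathaye problem.

The proof of Theorem A goes as follows. After a linear projection, Montel's theorem organizes the sheets of the embeddings into nested clusters, and these define a tower of finite covers. Over a small circle around the branch locus the sheets form iterated torus knots, which bound discs. The Fox–Milnor condition then determines all the winding numbers. From these we deduce that every step of the tower is given by one monic equation. Hence the tower is flat, and smoothness descends from the source.

The shape of the tower is the one found in [2]. Iterated torus knots were applied to the Abhyankar–Moh theorem by L. Rudolph [11].

*Chapter I* collects the tools. In *Chapter II* we construct the tower. *Chapter III* contains the computation of the winding numbers and the proof of Theorem A. In *Chapter IV* we prove Theorems B and C and give examples.

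## Chapter I. Finite maps and cables

This chapter fixes notation and states the known results that we use. We refer to [4], [5] for complex spaces and to [7] for knots.

### I.1. Finite maps

Let $B\subset\mathbb C^n$ be a ball and $\Delta\subset B$ a hypersurface, possibly empty.

**(F1)** A finite unramified cover of $B\setminus\Delta$ extends uniquely to a finite branched cover of $B$ by a normal complex space, and morphisms of covers extend too [4]. Near a smooth point of $\Delta$, choose coordinates $(x_1,x')$ with $\Delta=\{x_1=0\}$. There the cover is a disjoint union of maps $(\tau,x')\mapsto(\tau^m,x')$. We call $m$ the *ramification index*.

**(F2)** On a normal space, holomorphic and meromorphic functions extend across analytic sets of codimension at least two. Locally bounded holomorphic functions extend across hypersurfaces [5]. In particular, norms and characteristic polynomials are defined for finite branched covers of normal spaces.

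**(F3)** A generically reduced complete intersection is reduced. If it is also smooth in codimension one, then it is normal [9, Section 23].

**(F4)** If $R\to S$ is a flat local homomorphism of Noetherian local rings and $S$ is regular, then $R$ is regular [9, Theorem 23.7].

### I.2. Functions omitting two values

We use the theorems of Montel and Picard in several variables [6, Chapters 5 and 6].

**(F5)** The holomorphic functions on a manifold that omit $0$ and $1$ form a normal family of maps to $\mathbb P^1$. By Hurwitz's theorem, on each connected component a limit either omits $0,1,\infty$ or is identically equal to one of these values.

**(F6)** A holomorphic function on the complement of $\{x_1=0\}$ in a polydisc that omits $0$ and $1$ extends meromorphically to the polydisc.

### I.3. Closed braids and cables

Let $D=\{|x_1|\le\varepsilon\}$. We regard $D\times\{|y|\le R\}$, with $R$ large and corners rounded, as the $4$-ball.

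A closed braid in $\partial D\times\mathbb C$ is described by its *strands*. These are functions $Y(\theta)$, where $x_1=\varepsilon e^{i\theta}$, which have a common period $2\pi N$ and are permuted by $\theta\mapsto\theta+2\pi$. For a nowhere vanishing function $g$ of period $2\pi N$, put
$$w(g)=\frac1{2\pi N}\int_0^{2\pi N}d\arg g .$$
The linking number of two disjoint closed braids is $\sum w(Y-Y')$, where $Y$ runs over the strands of the first and $Y'$ over those of the second.

An *$(a,c)$-cable* of a knot $K$ is a knot on the boundary of a tubular neighbourhood of $K$ that runs $a$ times along $K$ and has linking number $c$ with $K$. The integers $a$ and $c$ are coprime. If $a\ge 2$ and $A_K$ is the Alexander polynomial of $K$, then the Alexander polynomial of the cable is
$$A_K(T^a)\,\frac{(T^{a|c|}-1)(T-1)}{(T^a-1)(T^{|c|}-1)} .$$

The theorem of Fox and Milnor [3] states that if $K$ bounds a smoothly embedded disc in the $4$-ball, then $A_K(T)=\pm T^j g(T)g(T^{-1})$ for some $g\in\mathbb Z[T]$. In that case every root of unity has even multiplicity in $A_K$.

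**Lemma I.1.** *Let $K_0$ be the unknot and, for $1\le l\le h$, let $K_l$ be an $(a_l,c_l)$-cable of $K_{l-1}$ with $a_l\ge2$. If $K_h$ bounds a smoothly embedded disc in the $4$-ball, then $c_l=\pm1$ for every $l$.*

*Proof.* Put $v_l=a_{l+1}\cdots a_h$, so that $v_0>v_1>\dots>v_h=1$. The cabling formula gives
$$A_{K_h}(T)=\frac{T-1}{T^{v_0}-1}\prod_{l=1}^h\frac{T^{|c_l|v_{l-1}}-1}{T^{|c_l|v_l}-1}.$$
Consider the list of exponents
$$1,\quad v_0,\quad |c_l|v_{l-1},\quad |c_l|v_l\qquad(1\le l\le h).$$
Every integer occurs in it an even number of times. Otherwise, let $N$ be the largest one that does not. A primitive $N$-th root of unity would then have odd multiplicity in $A_{K_h}$.

We argue by descending induction on $l$. Suppose that $|c_j|=1$ for $j>l$. The entry $1$ and the entries with index $j>l$ cancel in pairs, leaving one copy of $v_l$. Apart from $|c_l|v_l$, all the other entries are at least $v_{l-1}>v_l$. Hence $|c_l|v_l=v_l$. ∎

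## Chapter II. The tower associated with a sequence of embeddings

In this chapter and in Sections III.1 and III.2, $f$ is a finite germ and $f_k\to f$ is a sequence as in condition (1) of Theorem A. We pass to subsequences without changing notation.

### II.1. Projection

Choose linear coordinates $(x,y)\in\mathbb C^n\times\mathbb C$ such that $\pi=x\circ f$ is finite at $0$. Write $f=(\pi,y)$ and $f_k=(\pi_k,y_k)$.

Choose balls $U$ and $B$ centred at $0$ such that $f_k\to f$ near $\overline U$ and
$$\pi^{-1}(0)\cap\overline U=\{0\},\qquad \overline B\cap\pi(\partial U)=\emptyset .$$
Put $X=U\cap\pi^{-1}(B)$. Then $\pi:X\to B$ is a finite branched cover. Every component of $X$ maps onto $B$ and so contains $0$. Thus $X$ is connected, and this remains true when $B$ is shrunk.

Let $\Delta$ be the branch locus, $B^\circ=B\setminus\Delta$ and $X^\circ=\pi^{-1}(B^\circ)$. On every relatively compact open subset of $X^\circ$, for large $k$, there is a unique holomorphic map $\iota_k$ close to the inclusion such that $\pi_k\circ\iota_k=\pi$. Put
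$$Y_k=y_k\circ\iota_k .$$
Since $f_k$ is injective, *$Y_k$ is injective on every fibre of $\pi$.* All statements about $Y_k$ are understood on compact subsets of $X^\circ$, for large $k$.

### II.2. Clusters

The triples $(p,q,q')$ of distinct points in a fibre of $\pi$ form a finite unramified cover of $B^\circ$. On this cover the functions
$$\rho_k(p,q,q')=\frac{Y_k(q)-Y_k(p)}{Y_k(q')-Y_k(p)}$$
omit $0$ and $1$. By (F5) and a diagonal argument, we may assume that they converge locally uniformly to a map $\rho$ with values in $\mathbb P^1$.

Fix $p\in X^\circ$, and measure distances in its fibre by $|Y_k(q)-Y_k(q')|$. The other points of the fibre fall into non-empty classes $A_1(p),\dots,A_r(p)$ with two properties:

- points in the same class have comparable distances from $p$ as $k\to\infty$;
- the distances from $p$ to $A_{i+1}(p)$ are negligible compared with those to $A_i(p)$.

By (F5), the number $r$ and the sizes of the classes are locally constant in $p$. They are therefore constant, since $X^\circ$ is connected.

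**Definition II.1.** For $0\le i\le r$, the *cluster of level $i$* containing $p$ is
$$C_i(p)=\{p\}\cup A_{i+1}(p)\cup\dots\cup A_r(p).$$
Two points *split at level $i$* if they lie in the same cluster of level $i-1$ and in different clusters of level $i$.

**Lemma II.2.** *The clusters of level $i$ partition each fibre.*

*Proof.* The diameter of a cluster is negligible compared with its distance from the rest of the fibre. Two sets with this property are nested or disjoint. Clusters of the same level have the same cardinality, so they are equal or disjoint. ∎

The clusters of level $i$ therefore form an unramified cover $X_i^\circ$ of $B^\circ$. By (F1) we obtain a tower of connected normal spaces
$$X=X_r\longrightarrow X_{r-1}\longrightarrow\dots\longrightarrow X_0=B .$$
Each map is finite of degree at least two. Each $X_i$ has a single point over $0$, which we also denote by $0$.

### II.3. Rescaled limits

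**Proposition II.3.** *After enlarging the hypersurface $\Delta$, the following holds for $1\le i\le r$. There are a meromorphic function $\eta_i$ on $X_i$ and nowhere vanishing holomorphic functions $s_{i,k}$, defined on any compact subset of $X_{i-1}^\circ$ for large $k$, such that:*

1. *$\eta_i$ is holomorphic on $X_i^\circ$, and on each fibre of $X_i^\circ\to X_{i-1}^\circ$ it is injective and has sum zero;*
2. *for $p,q$ in the same cluster of level $i-1$,*
$$\frac{Y_k(p)-Y_k(q)}{s_{i,k}}\longrightarrow\eta_i(p)-\eta_i(q)\quad\text{locally uniformly.}\tag{1}$$

*Proof.* Let $\overline Y_k$ be the mean of $Y_k$ over the clusters of level $i-1$. Locally on $X_{i-1}^\circ$, choose two points $p_0,q_0$ of the cluster that split at level $i$. Then
$$\frac{Y_k-\overline Y_k}{Y_k(q_0)-Y_k(p_0)}$$
converges to a holomorphic function $\xi$, whose values are affine combinations of finite values of $\rho$. It is constant on the clusters of level $i$, separates them, and has sum zero. Another choice of $p_0,q_0$ multiplies $\xi$ by a nowhere vanishing function on the base $X_{i-1}^\circ$.

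Choose a polynomial $\vartheta$ on $\mathbb C^n$ such that $\sum_{p\in C}\vartheta(p)\xi(p)\neq0$ for one cluster $C$ of level $i-1$. Define
$$s_{i,k}(C)=\sum_{p\in C}\vartheta(p)\big(Y_k(p)-\overline Y_k\big),\qquad \eta_i=\frac{\xi}{\sum_{p\in C}\vartheta(p)\xi(p)} .$$
Since $X_{i-1}^\circ$ is connected, $\eta_i$ is a well defined meromorphic function on $X_i^\circ$. Both assertions hold wherever its denominator is non-zero, that is, away from the image of its polar set.

It remains to extend $\eta_i$ to $X_i$. Near a smooth point of $\Delta$, substitute $x_1=\tau^N$, with $N$ divisible by all the ramification indices. The values of $\vartheta$ become holomorphic in $(\tau,x')$. The finite values of $\rho$ become meromorphic, by (F5) and (F6). Hence $\eta_i$ is meromorphic over the smooth points of $\Delta$, and then everywhere by (F2).

Finally, we add to $\Delta$ the images of the polar sets of the $\eta_i$. ∎

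From now on, $\Delta$, $B^\circ$ and $X_i^\circ$ refer to the enlarged hypersurface. By (1), $|s_{i,k}|$ is locally comparable to the diameter of the cluster of level $i-1$. In particular $s_{i+1,k}/s_{i,k}\to0$.

**Remark II.4.** Let $\overline y\in\mathcal O(B)$ be the mean of $y$ over the fibres of $\pi$, and suppose that $y\ne\overline y\circ\pi$. By Hurwitz's theorem, each difference $y(p)-y(q)$ is locally either identically zero or nowhere zero over $B^\circ$. So the clusters of level one are the fibres of $f$. In this case we may and do choose
$$s_{1,k}=1,\qquad \eta_1=y-\overline y .$$

## Chapter III. Limits of embeddings

Here we show that a suitable multiple of $\eta_i$ embeds $X_i$ in $X_{i-1}\times\mathbb C$. We first work on a disc transversal to $\Delta$. The proof of Theorem A is in Section III.3.

### III.1. Winding numbers on a transversal disc

Fix a smooth point of $\Delta$, coordinates centred there with $\Delta=\{x_1=0\}$, and the disc
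$$D=\{|x_1|\le\varepsilon,\ x'=0\}.$$
By (F1), $\pi^{-1}(D)$ is a disjoint union of discs. In a chart $(\tau,x')$ around one of them, $\{x'\circ\pi_k=0\}$ is a graph over the $\tau$-axis for large $k$. On this graph $x_1\circ\pi_k$ converges to a power of $\tau$. Hence each disc of $\pi^{-1}(D)$ is approximated by a smoothly bounded disc in $\pi_k^{-1}(D)$, of the same degree over $D$. The map $f_k$ embeds these discs disjointly in $D\times\mathbb C$.

A *sheet* is a lift $p:\mathbb R\to X^\circ$ of $\theta\mapsto(\varepsilon e^{i\theta},0)$. Put $\sigma p(\theta)=p(\theta+2\pi)$.

A sheet $p$ runs along the boundary of a disc of $\pi^{-1}(D)$. Let $p_i\in X_i$ be the image of the centre of this disc, and let $m_i(p)$ be the ramification index of $X_i\to B$ at $p_i$. Then $p$ and $\sigma^jp$ lie in the same cluster of level $i$ if and only if $m_i(p)$ divides $j$.

For distinct sheets put $w_k(p,q)=w(Y_k(p)-Y_k(q))$. Suppose that $p,q$ split at level $i$, and put $m=m_{i-1}(p)$. By (1), for large $k$,
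$$w_k(p,q)=\operatorname{ord}\big(\eta_i(p)-\eta_i(q)\big)+\frac{\kappa_k}{m}.\tag{2}$$
Here $\operatorname{ord}x_1=1$, and $\kappa_k\in\mathbb Z$ is the winding number of $s_{i,k}$ along the circle around $p_{i-1}$ that covers $\partial D$. In particular, $w_k(p,q)$ depends only on the clusters of level $i$ containing $p$ and $q$.

**Proposition III.1.** *Let $\varepsilon$ be small and then $k$ large. If $p,q$ split at level $i$ and $m=m_{i-1}(p)$, then*
$$w_k(p,q)+1-\frac1m=\begin{cases}1/m_i(p)&\text{if }p_i=q_i,\\[2pt] 0&\text{if }p_i\ne q_i.\end{cases}$$

*Proof.* Fix $p$ and put $m_i=m_i(p)$. Let $K$ be the knot whose strands are the functions $Y_k(\sigma^jp)$, with $j$ taken modulo $m_r$.

*Step 1: $K$ is an iterated cable.* We first refine the chain $1=m_0\mid m_1\mid\dots\mid m_r$.

If $m_i>m_{i-1}$, expand $\eta_i=\sum\gamma_\alpha\tau^\alpha$ on the disc through $p_i$, where $\tau^{m_i}=x_1$. Starting from $m_i/m_{i-1}$, take successive greatest common divisors with the exponents that occur, in increasing order. The result eventually becomes $1$, because $\eta_i$ separates the fibres over $X_{i-1}^\circ$. Each time it drops to a new value $e$, record the number $m_i/e$ and the exponent responsible.

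Doing this for every $i$ gives a chain
$$1=n_0\mid n_1\mid\dots\mid n_h=m_r,\qquad a_l:=n_l/n_{l-1}\ge2,$$
which contains all the $m_i$. If $n_l$ comes from level $i$ and exponent $\alpha$, put
$$g_l=s_{i,k}\,\gamma_\alpha\tau^\alpha,\qquad \zeta_l=\exp(2\pi\sqrt{-1}\,\alpha\, n_{l-1}/m_i),$$
where $g_l$ is evaluated along $p$. Then $\zeta_l$ is a primitive $a_l$-th root of unity, and $g_l(\theta+2\pi n_{l-1})=\zeta_lg_l(\theta)$.

The terms of $\eta_i$ with exponent smaller than $\alpha$ are invariant under $\sigma^{n_{l-1}}$. Hence, given $\delta>0$, for small $\varepsilon$ and then large $k$, formula (1) gives
$$\big|Y_k(\sigma^{jn_{l-1}}p)-Y_k(p)-(\zeta_l^j-1)g_l\big|\le\delta|g_l|,\qquad |g_{l+1}|\le\delta|g_l|\tag{3}$$
for all $j$ and $\theta$. The second inequality follows from the increase of the exponents within one level, and from $s_{i+1,k}/s_{i,k}\to0$ between levels.

Let $\beta_l$ be the mean of the $Y_k(\sigma^jp)$ with $n_l\mid j$. It has period $2\pi n_l$, and (3) gives
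$$|\beta_l-\beta_{l-1}-g_l|\le2\delta|g_l| .$$
For small $\delta$, it follows from (3) that $\beta_l$ describes a knot $K_l$ with $n_l$ strands, and that the tube of radius $2|g_l|$ around $K_{l-1}$ is embedded. Inside this tube, linear interpolation is an isotopy from $K_l$ to the knot described by $\beta_{l-1}+g_l$. So $K_l$ is an $(a_l,c_l)$-cable of $K_{l-1}$ for some $c_l$. Moreover $K_0$ is the unknot and $K_h=K$.

*Step 2: the case $p_i=q_i$.* Put $w_l=w(g_l)$. Let $\omega_l$ be the sum of $w(Y-Y')$ over the ordered pairs of distinct strands of $K_l$. Counting pairs of strands gives
$$c_l=n_lw_l+a_l\omega_{l-1},\qquad \omega_l=a_l^2\omega_{l-1}+(a_l-1)n_lw_l .$$
Therefore
$$\omega_l-(n_l-1)=a_l\big(\omega_{l-1}-(n_{l-1}-1)\big)+(a_l-1)(c_l-1),\tag{4}$$
and the left side is zero for $l=0$.

The knot $K$ bounds an embedded holomorphic disc in $D\times\mathbb C$. By Lemma I.1, $c_l=\pm1$ for all $l$.

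Let $P(x_1,y)$ be the reduced monic equation of this disc. Then $\omega_h$ is the winding number of the discriminant of $P$ along $\partial D$. It thus equals the number of zeros of $\partial P/\partial y$ on the disc. Since the disc is smooth, these zeros are the critical points of $x_1$, with the same multiplicities. The Riemann–Hurwitz formula gives $\omega_h=n_h-1$.

Now (4) forces $c_l=1$ and $\omega_l=n_l-1$ for every $l$. Consequently
$$w_l=\frac1{n_l}+\frac1{n_{l-1}}-1 .$$
These numbers strictly decrease with $l$. On the other hand, within one level the numbers $w_l$ strictly increase, because the exponents do. Hence each level $i$ with $m_i>m_{i-1}$ contributes exactly one index $l$, and for this index $(n_{l-1},n_l)=(m_{i-1},m_i)$.

If $p,q$ split at level $i$ and $p_i=q_i$, then $q$ lies in the same cluster of level $i$ as some $\sigma^jp$. So $w_k(p,q)=w_l$, which is the first formula. We also record that, for $m=m_{i-1}$,
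$$\sum_{j=1}^{m-1}w_k(p,\sigma^jp)=\frac{m-1}{m}.\tag{5}$$
This is the equality $\omega_l=n_l-1$ for the index $l$ with $n_l=m$.

*Step 3: the case $p_i\ne q_i$.* The embedded discs corresponding to $p$ and $q$ are disjoint, so their boundaries have linking number zero. By invariance under $\sigma$, this means that
$$\sum_{j\bmod m_r(q)}w_k(p,\sigma^jq)=0 .$$
If $m\nmid j$, then $\sigma^jq$ and $\sigma^jp$ lie in the same cluster of level $i-1$, and this cluster does not contain $p$. Hence $w_k(p,\sigma^jq)=w_k(p,\sigma^jp)$. By (5), the numbers
$$o_j=w_k(p,\sigma^jq)+1-\frac1m,\qquad m\mid j,$$
have mean zero. In particular one of them is at most zero.

By (2), on this cluster $w_k+1-1/m$ differs by a constant from the order of the difference of the values of $\eta_i$. It therefore satisfies the ultrametric inequality. Two sheets $\sigma^jq$, $\sigma^{j'}q$ with $m\mid j,j'$ either have the same value of $\eta_i$, or have $w_k+1-1/m>0$ by Step 2. It follows that all the $o_j$ are equal, and so they all vanish. ∎

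**Corollary III.2.** *Let $b\in X_{i-1}$ lie over a smooth point of $\Delta$, with ramification index $m$. For large $k$, the integer*
$$\nu(b)=\kappa_k+m-1$$
*is independent of $k$, and it is locally constant in $b$.*

*Let $u$ be a meromorphic function near $b$ whose divisor is $\nu(b)$ times the reduced preimage of $\Delta$. Then $u\eta_i$ is holomorphic over a neighbourhood of $b$. Together with the projection, it embeds $X_i$ in $X_{i-1}\times\mathbb C$ over that neighbourhood.*

*Proof.* For $p,q$ splitting at level $i$, the difference $\eta_i(p)-\eta_i(q)$ has no zeros or poles over $B^\circ$. It is thus a fractional power of $x_1$ times a unit, and its order is locally constant along $\Delta$. By (2) and Proposition III.1,
$$\operatorname{ord}\big(\eta_i(p)-\eta_i(q)\big)+\frac{\nu(b)}m=\begin{cases}1/m_i(p)&\text{if }p_i=q_i,\\ 0&\text{if }p_i\ne q_i.\end{cases}$$
Such pairs exist because $X_i\to X_{i-1}$ has degree at least two. This proves the first assertion.

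The same formula shows that the differences of the values of $u\eta_i$ on the fibres are bounded. These values have sum zero, so $u\eta_i$ is bounded and hence holomorphic. It takes different values at different points over $b$.

At a point $p_i$ with $m_i(p)=m$, the projection is a local isomorphism. At a point with $m_i(p)>m$, the formula shows that $\partial(u\eta_i)/\partial\tau\ne0$. In both cases we obtain an immersion. ∎

### III.2. The equations of the tower

The integers $\nu(b)$ define a Weil divisor $E_i$ on $X_{i-1}$, supported over $\Delta$. We do not yet know that $X_{i-1}$ is smooth, so we must prove that $E_i$ is principal.

**Proposition III.3.** *After shrinking $B$, for $1\le i\le r$ there is a meromorphic function $u_i$ on $X_{i-1}$ with divisor $E_i$. For any such function, $u_i\eta_i$ identifies $X_i$ with a hypersurface*
$$\{P_i=0\}\subset X_{i-1}\times\mathbb C,\qquad P_i\in\mathcal O(X_{i-1})[T]\ \text{monic}.$$

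*Proof.* Assume the statement for the indices smaller than $i$.

*Step 1: $E_i$ is principal.* Consider the function
$$J=\prod_{j<i}\frac{\partial P_j}{\partial T}(u_j\eta_j)$$
on $X_{i-1}$. Over $B\setminus\operatorname{Sing}\Delta$ all the $X_j$ are smooth, and there $J$ is locally a unit times the Jacobian of $X_{i-1}\to B$. So $J$ has no zeros on $X_{i-1}^\circ$, and it vanishes to order $m-1$ at the points $b$ of Corollary III.2. Hence, for large $k$, *the function $s_{i,k}J$ has winding number $\nu(b)$ around $b$.*

Let $e$ be the degree of $X\to X_{i-1}$. Since $X$ is smooth, the pull-back of $E_i$ to $X$ is principal near $0$. Taking a norm and shrinking $B$, we get a meromorphic function $V$ on $X_{i-1}$ with divisor $eE_i$. We show that $V$ has an $e$-th root near $0$.

Choose balls $U'\subset X$ and $B'\subset B$ centred at $0$, with $\pi^{-1}(B')\subset U'$. Let $\gamma$ be a loop in $X_{i-1}^\circ$ over $B'$. A positive multiple of $\gamma$ lifts to a loop in $U'\cap X^\circ$. Since $U'$ is a ball, this lift is homologous in $U'\cap X^\circ$ to a finite integer combination of boundaries of small transversal discs as in Section III.1.

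The loop $\gamma$ and a chain realizing this homology are compact. So, for large $k$, the function $V/(s_{i,k}J)^e$ is defined and nowhere zero on both. It has winding number zero on each of the finitely many circles, hence on the lift, and hence on $\gamma$.

Thus the winding number of $V$ along every such $\gamma$ is divisible by $e$. Therefore $V=u_i^e$ on the part of $X_{i-1}^\circ$ over $B'$. By (F2), $u_i$ extends meromorphically, and its divisor is $E_i$. We replace $B$ by $B'$.

*Step 2: the equation.* By Proposition II.3 and Corollary III.2, over $B\setminus\operatorname{Sing}\Delta$ the function $u_i\eta_i$ is holomorphic and embeds $X_i$ in $X_{i-1}\times\mathbb C$. By (F2) it is holomorphic everywhere.

Let $P_i$ be its characteristic polynomial over $X_{i-1}$, and put $Z=\{P_i=0\}$. By the inductive hypothesis $Z$ is a local complete intersection. It is generically reduced, hence reduced by (F3).

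The finite map $X_i\to Z$ is then an isomorphism over $B\setminus\operatorname{Sing}\Delta$, where $X_i$ is smooth. So $Z$ is smooth in codimension one, and it is normal by (F3). Hence $X_i\to Z$ is an isomorphism. ∎

### III.3. Proof of Theorem A

*(1) implies (3).* By Proposition III.3, $\mathcal O_{X_i,0}$ is free over $\mathcal O_{X_{i-1},0}$. So the regular ring $\mathcal O_{X,0}$ is free over every $\mathcal O_{X_i,0}$. By (F4), every germ $(X_i,0)$ is smooth.

The map $h_i:X_i\to X_{i-1}$ is the projection of a smooth hypersurface of $X_{i-1}\times\mathbb C$. It is therefore elementary.

If $y=\overline y\circ\pi$, then $f=j\circ h_1\circ\dots\circ h_r$, where $j(x)=(x,\overline y(x))$.

Otherwise we use Remark II.4. At level one we have $s_{1,k}=1$ and $m=1$. So $E_1=0$, and we can take $u_1=1$. Then $y-\overline y$ embeds $X_1$ in $B\times\mathbb C$, and so does $y$. Calling the latter embedding $j$, we have $f=j\circ h_2\circ\dots\circ h_r$.

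*(3) implies (2).* This is a local form of the constructions in [10] and [2]. Since $h_i$ is elementary, there is a function $\lambda_i$, vanishing at $0$, such that $(h_i,\lambda_i)$ is an immersion at $0$. Choose biholomorphic germs $\Psi_0,\dots,\Psi_r$ of $(\mathbb C^n\times\mathbb C,0)$ with
$$\Psi_0(z,0)=j(z),\qquad \Psi_i(z,0)=(h_i(z),\lambda_i(z))\quad(i\ge1).$$
Choose polydiscs $W_i$ centred at $0$ such that $\Psi_i$ is injective on $W_i$ and $\Psi_i(W_i)\subset W_{i-1}$ for $i\ge 1$. Put $S_t(z,v)=(z,tv)$ and
$$f_t(z)=\Psi_0\circ S_t\circ\Psi_1\circ\dots\circ S_t\circ\Psi_r(z,0).$$
This is defined for $(z,0)\in W_r$ and $|t|<1$. It is an embedding for $t\ne0$, and $f_0=f$.

Finally, (2) clearly implies (1). Finite germs $(\mathbb C^n,0)\to(\mathbb C^n,0)$ are surjective, so in (3) the image of $f$ is the image of $j$, which is smooth. ∎

## Chapter IV. Applications and examples

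### IV.1. Limit sets

**Lemma IV.1.** *Let $f_k:N\to M$ be embeddings converging locally uniformly to $f$, with $\dim M=\dim N+1$. If $p$ and $p'$ are isolated points of the same fibre of $f$, then the germs $f(N,p)$ and $f(N,p')$ are smooth and equal. In particular, if $N$ is compact and $f$ is finite, then $f(N)$ is a smooth hypersurface.*

*Proof.* Both germs are smooth by Theorem A. Assume $p\ne p'$, and apply the set-up of Section II.1 at $p$, with $p'\notin\overline U$.

For large $k$, the map $\pi_k:U\cap\pi_k^{-1}(B)\to B$ is finite, of the same degree as $\pi$. Let $G_k(x,y)$ be the characteristic polynomial of $y_k$ for this cover. The $G_k$ converge to a function $G$ whose zero set is $f(X)$.

Since $f_k$ is injective, $G_k\circ f_k$ has no zeros on a fixed neighbourhood of $p'$. Its limit $G\circ f$ vanishes at $p'$, so it vanishes identically near $p'$ by Hurwitz's theorem. ∎

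*Proof of Theorem B.* Let $p\in\Omega'$. Choose a smooth hypersurface germ $S=\{\ell=0\}$ meeting the fibre of $F$ through $p$ only at $p$. The maps $F_k$ are biholomorphic onto their images, so $F|_S$ is a finite limit of embeddings. By Theorem A, its image $H$ is smooth.

Choose coordinates with $H=\{y=0\}$ and write $F=(\pi,y)$. We claim that $y$ vanishes near $p$. The germ $(\pi,\ell)$ is finite, so it has a representative that is a finite branched cover of a polydisc. Every irreducible component of a fibre of $\pi$ then meets $S$. Since $F$ has rank $n$, the function $y$ is constant on the components of a general fibre of $\pi$. It vanishes on $S$, so it vanishes identically.

Thus, near each point of $\Omega'$, the map $F$ is an open map to a smooth hypersurface. If $F(p)=F(p')$, the two hypersurface germs coincide, by Lemma IV.1 applied to the union of two disjoint slices. These germs give $F(\Omega')$ the structure of an injectively immersed manifold. ∎

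### IV.2. Polynomial embeddings

*Proof of Theorem C.* After a translation we may assume that $\varphi(0)=0$. Let $w_1,\dots,w_n$ be the weights, let $d_j$ be the weighted degree of the component $\varphi_j$, and let $\overline\varphi_j$ be its leading form.

Suppose first that no component is zero. The maps with components
$$t^{d_j}\varphi_j(t^{-w_1}z_1,\dots,t^{-w_n}z_n),\qquad t\ne0,$$
are embeddings. As $t\to0$ they converge to the map $\overline\varphi$, which is finite and satisfies $\overline\varphi^{-1}(0)=\{0\}$. By Theorem A, the hypersurface $\overline\varphi(\mathbb C^n)$ is smooth at $0$.

Its reduced equation is weighted homogeneous for the positive weights $d_j$, and it has a linear term. Hence, for some $j$,
$$\overline\varphi_j=Q(\overline\varphi_i:\ i\ne j),$$
where $Q$ is weighted homogeneous of degree $d_j$.

Replace $\varphi_j$ by $\varphi_j-Q(\varphi_i:i\ne j)$. This is a tame change of coordinates, and it lowers $d_j$. The hypothesis is preserved, because the forms $\overline\varphi_i$ with $i\ne j$ already have $0$ as their only common zero.

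After finitely many steps one component is zero. So we may assume that $\varphi=(\psi,0)$, with $\psi:\mathbb C^n\to\mathbb C^n$ injective. The same rescaling exhibits $\overline\psi$ as a finite limit of injective maps. By Hurwitz's theorem it is injective, so its differential at $0$ is invertible.

Therefore, after a permutation, $d_i=w_i$ for every $i$. Each $\psi_i$ is then a linear form in the variables of weight $w_i$, plus a polynomial in the variables of smaller weight. Thus $\psi$ is block triangular with invertible linear diagonal blocks, and so it is a tame automorphism. We conclude by composing with $\psi^{-1}\times\mathrm{id}$. ∎

### IV.3. Examples

**Example IV.2.** Finiteness cannot be removed from Theorem A. For $t\ne0$, the map
$$(u,v)\longmapsto(u,\;uv,\;uv^2+tv)$$
is an embedding of $\mathbb C^2$. The limit has generic rank two and contracts the line $u=0$. The only reduced irreducible hypersurface germ containing its image is the quadric cone, which is singular.

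**Example IV.3.** A smooth image is not sufficient. The germ $(z,w)\mapsto(zw,\,z^2+w^3)$ has degree $5$ and zero differential at the origin. Since $5$ is prime, any factorization into finite germs has only one factor that is not biholomorphic, and that factor is not elementary. By Theorem A, the map
$$(z,w)\longmapsto(zw,\;z^2+w^3,\;0)$$
is not a limit of embeddings on any neighbourhood of $0$.

**Example IV.4.** Let $f:(\mathbb C^2,0)\to(\mathbb C^3,0)$ be any finite germ whose image is a rational double point, for instance $(z^2,zw,w^2)$ composed with a finite germ of $(\mathbb C^2,0)$. The image is normal, so its general plane sections near the origin are smooth, and the one-dimensional theorem gives no obstruction on them. Nevertheless, by Theorem A, $f$ is not a limit of embeddings.
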